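\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}P^2}
\newcommand{\cd}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\msi}{{\rm M}_1}
\newcommand{\pr}{{\rm pr}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Col}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{The collapse of $\sigma$-model lumps has codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
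\maketitle

\begin{abstract}
The $L^2$ geometry of spaces of rational maps predicts that a $\sigma$-model lump can shrink to a point in finite time, but that a generic shrinking lump narrowly fails to do so. Both predictions are proved here for the full wave map equation, with no symmetry assumption on the solution, the domain surface or the metric on the target two-sphere. In an explicit open set of smooth initial data describing a small, slowly shrinking lump, those which collapse directly form a hypersurface. On either side of it the lump reaches a positive minimum size and expands again, turning through almost $\pm\pi$. Such hypersurfaces occur arbitrarily close to the minimum energy for maps $S^2\to S^2$ of every nonzero degree, and for maps $\RP\to\RP$ of every absolute degree $n\geq3$.
\end{abstract}

\section{Introduction}

The field equation of the nonlinear $\sigma$-model on a Riemannian surface $\Sigma$, with target $N$, is the wave map equation for $u:\R\times\Sigma\to N$. If $N$ is a two-sphere, its minimal energy static solutions are (anti)holomorphic maps, known as lumps. A lump has no preferred size, and a basic question about the model is whether, and how often, a moving lump shrinks to a point.

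The geodesic approximation of Manton and Ward \cite{war} suggests an answer. It replaces the field equation by geodesic flow for the $L^2$ metric on the space of lumps. This metric is incomplete \cite{sadspe}. Speight \cite{spe} proved incompleteness for $\RP$ lumps also, and showed that the space $\msi$ of degree one rational maps has a boundary of codimension 2. Near such a boundary the size and phase of the lump form a complex number $\mu$ which moves on a nearly straight line. Collapse occurs if the line hits $0$, which is one real condition on the initial data. Otherwise the lump misses the boundary, turns through almost $\pi$, and grows again. The approximation has been justified away from the boundary \cite{spe2}, by Stuart's method \cite{stu}, but those estimates do not reach the singularity.

For equivariant maps $\R^{1+2}\to S^2$, blow-up was proved by Krieger, Schlag and Tataru \cite{kst}, Rodnianski and Sterbenz \cite{rodste} and Rapha\"el and Rodnianski \cite{rr}. The construction of \cite{kst} was carried over to the round sphere by Shahshahani \cite{sha}. The degree one collapse of \cite{rr} starts from smooth data and is stable among corotational maps, for which $\mu$ is real. It is expected to have codimension one, with the rotational instability just described, once $\mu$ may be complex. Kim \cite[Remark 1.6]{kim} records this as an open problem even within a weaker equivariant class. Related phenomena for other equations are studied in \cite{vdb,mrr,kk,dpw}. Outside symmetry, Duyckaerts, Jia, Kenig and Merle \cite{djkm} described the profile of blow-up near the ground state energy. Krieger, Miao and Schlag \cite{kms} proved that certain solutions of \cite{kst}, which have a shock on the light cone, persist under smooth perturbations vanishing near that cone. For recent work on harmonic spheres and singularities, see \cite{hs}.

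This paper proves the codimension one picture for smooth data, without symmetry, and for arbitrary metrics on the domain and target. The main point is that the condition for collapse is \emph{exactly} one equation: a transverse curve of initial data contains precisely one collapsing solution.

We use two ideas from \cite{rodste,rr}: the Bogomol'nyi factorization of the linearized operator, and a second order energy which improves on rescaling as the lump shrinks. Their Morawetz estimates are replaced by a compactness argument and the RAGE theorem \cite{rs}, which need no separation of variables. The resulting estimate applies to solutions of the linearized equation as well as to the velocity of the lump. This allows the invariant cone argument of stable manifold theory to be run all the way to the singular time.

Section \ref{para} defines the parameters of a lump and states the main theorem. Section \ref{adia} shows that, while the size changes by a bounded factor, $\mu$ and its first variation move as the geodesic approximation predicts. Section \ref{hyper} iterates this to prove the theorem. Closed surfaces, including $S^2$ and $\RP$, are treated in section \ref{closed}, and some remaining questions in section \ref{conc}. Three technical lemmas are proved in the appendix.

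\section{The parameters of a lump}\label{para}

Let $h$ be any smooth metric on $S^2$, with area $\A$ and Gauss curvature $k$. By uniformization we take it to be conformal to the round metric on $S^2\subset\R^3$. Since collapse is local, we first take the domain to be $\C$ with metric $c^{-2}|dx|^2$, where $c>0$ is smooth and $c-1$ has compact support. The bundle $u^*TS^2$ is a Hermitian line bundle with connection $D$. Formulae involving conjugates refer to any unitary frame. When taking limits we regard sections as $\R^3$-valued functions. We write $B_r=\{|x|<r\}$, $\jb x=(1+|x|^2)^{1/2}$ and $\|\cdot\|_q$ for the spatial $L^q$ norm, and fix a smooth cutoff $\zeta$ supported in $B_1$ and equal to $1$ on $B_{1/2}$.

The wave map equation is
\begin{equation}\label{wm}
D_tu_t=c^2(D_{x_1}u_{x_1}+D_{x_2}u_{x_2}).
\end{equation}
Let $\X_\rho$ be the Fr\'echet manifold of smooth data $(u,u_t)$ with $u$ of degree one and $(u,u_t)=({\rm const},0)$ outside $B_\rho$. Let $\X=\bigcup_\rho\X_\rho$. Topological statements about $\X$ refer to each $\X_\rho$. Local existence, smooth dependence on data and finite propagation speed are standard \cite{ss}. A solution stays smooth as long as $\|du\|_{H^1}$ stays bounded. Indeed the energy method then bounds $\frac{d}{dt}\log\|du\|_{H^2}$ by $C(1+\|du\|_\infty^2)$, which is at most $C\log(2+\|du\|_{H^2})$ by the Brezis--Gallou\"et inequality. The conserved energy is $\A+\eps^2$, where
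$$
\eps^2=\frac12\int_\C \left(c^{-2}|u_t|^2+|u_{x_1}+iu_{x_2}|^2\right).
$$

Let $\K\cong SO(3)$ be the set of rotations of the holomorphic inverse stereographic projection $\C\to S^2$. Each $M\in\msi$ is uniquely $Q((x-\xi)/\lambda)$, with $Q\in\K$, position $\xi\in\C$ and size $\lambda>0$. Write $M'=\cd_{x_1}M$ and $\Hs=L^2(\C,\jb x^{-4}dx;\R^3)$.

\begin{lemma}\label{projlem}
For $\eps$ small there is a map $u\mapsto\pr(u)\in\msi$ with $\|\nabla(u-\pr(u))\|_2\leq C\eps$, and with $u\circ\pr(u)^{-1}$ within $C\eps$ of the identity in $H^1(S^2)$. It commutes with M\"obius transformations of the domain and fixes $\msi$. Locally it is the restriction of a smooth map on an open subset of $\Hs$.
\end{lemma}

A solution with small $\eps$ therefore determines a smooth curve $M(t)=\pr(u(t))$, with parameters $Q(t),\xi(t),\lambda(t)$. For a section $g$, define complex numbers $v_g,\beta_g,\kappa_g$ by
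\begin{equation}
d\pr_u(g)=-\left(v_g+\beta_g(x-\xi)+\kappa_g(x-\xi)^2\right)M'.
\end{equation}
The corresponding variation of $\log\lambda$ is $\re\beta_g$. We omit the subscript when $g=u_t$. For the model motion $Q((x-\xi(t))/\mu(t))$ one has $v=\dot\xi$ and $\beta=\dot\mu/\mu$, so $\im\beta$ is the rate of internal rotation. Define the \emph{speed} $b$ and the \emph{impact angle} $\varphi$ by
$$
-\lambda\beta/c(\xi)=be^{i\varphi}.
$$

At a given time $t_0$ we \emph{normalize} the solution as follows. Use $(x-\xi)/\lambda$ and $c(\xi)(t-t_0)/\lambda$ as coordinates, with parameters frozen at $t_0$. Then (\ref{wm}) keeps its form, now with $c(0)=1$ and $|\nabla^jc|\leq C_j\lambda^j$. In these units $|v|+b\leq C\eps$. Let $e_0,e_1,e_2$ be the image of the frame $\cd_t,c\cd_{x_1},c\cd_{x_2}$ under the constant Lorentz boost of velocity $v$. Finally, replace $x$ by $x-vt$. With $\gamma=(1-|v|^2)^{-1/2}$ and $e_\pm=e_1\pm ie_2$, we then have
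\begin{equation}\label{frame}
e_0=\gamma\left(\cd_t+(c-1)v\cdot\nabla\right),\qquad e_+=ve_0+c\,\ell,
\end{equation}
where $\ell=\cd_{x_1}+i\cd_{x_2}+O(|v|^2)$ is a \emph{constant} complex spatial vector. Write $D_a=D_{e_a}$, $D_\pm=D_1\pm iD_2$, $A=D_\ell$, and
\begin{gather*}
\psi=du(e_0),\qquad \chi=du(e_1)+i\,du(e_2),\qquad p=du(e_1)-i\,du(e_2),\\
\Psi=(D_0\psi,D_+\psi).
\end{gather*}
Here $\psi$ is the velocity of the field in the rest frame of the lump, and $\Psi$ measures its failure to be a static zero mode.

Let $C_*=2\sup_{Q\in\K}\|xQ'\|_{L^2(B_1)}$. Given $\alpha,K,\eps_0$, let $\U\subset\X$ be the open set on which
\begin{equation}\label{Udef}
\begin{gathered}
\eps<\eps_0,\qquad \lambda<b^{10},\qquad |\varphi|<3\alpha,\\
\|\psi\|_{L^2(B_1)}<C_*b,\qquad \|\Psi\|_2<Kb^2,
\end{gathered}
\end{equation}
the norms being taken after normalization.

\begin{thm}\label{main}
There is $K=K(h,c)$ such that, for each $\alpha\in(0,10^{-3})$ and all sufficiently small $\eps_0$, the set $\U$ is a disjoint union $\U_-\cup\Col\cup\U_+$, with $\U_\pm$ open, and the following hold.
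\begin{enumerate}
\item[(i)] A solution with data in $\Col$ blows up at a finite time $T$. Its position converges, its size decreases strictly, and
$$C^{-1}(T-t)^{1+\alpha}\leq\lambda(t)\leq C(T-t),$$
with $C$ depending on the solution.
\item[(ii)] For data in $\U_\pm$ there are times $0\leq t'<t''$ such that the solution is smooth on $[0,t'']$, $\lambda(t'')=\lambda(t')$, and $\lambda_{\min}:=\min_{[0,t'']}\lambda$ satisfies $\alpha/3<\lambda_{\min}/\lambda(t')<4\alpha$. Moreover
$$\pi-7\alpha<\mp\int_{t'}^{t''}\im\beta\,dt<\pi .$$
\item[(iii)] $\Col$ meets every $\X_\rho$, and is a hypersurface in it. That is, each point of $\Col$ has a chart $(\sigma,z)$, with $\sigma\in\R$, in which $\Col$ is the graph of a continuous function $\sigma=\sigma_*(z)$ and $\U_\pm=\{\pm(\sigma-\sigma_*(z))>0\}$. For each $z$, as $\sigma\to\sigma_*$,
$$C^{-1}|\sigma-\sigma_*|^{1+\alpha}\leq\lambda_{\min}\leq C|\sigma-\sigma_*|^{1-\alpha}.$$
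\end{enumerate}
The times $T$ and $t''$ are at most $C(h,c)\lambda(0)/b(0)$.
\end{thm}

\section{The adiabatic limit}\label{adia}

Throughout this section solutions are normalized at $t=0$, and $\lambda,b,v$ denote the values at that time. The frame $e_a$ is parallel up to $O(\lambda)$. So, modulo $O(\lambda|du|)$,
\begin{equation}\label{basic}
D_0\psi=D_-\chi=D_+p,\qquad D_0\chi=D_+\psi,\qquad D_0p=D_-\psi .
\end{equation}
For a section $w$, put $W=(W_1,W_2)=(D_0w,D_+w)$. Let $L$ be the linearized wave map operator, so that, modulo $O(\lambda|Dw|)$,
$$Lw=D_0^2w+R(w,\psi)\psi-\sum_{a=1,2}\left(D_a^2w+R(w,du(e_a))du(e_a)\right).$$
The target curvature is $R(f,g)=-ik\,\im(\bar fg)$. Hence, again modulo $O(\lambda|Dw|)$,
\begin{equation}\label{lin}
D_0W_1=D_-W_2+G+Lw,\qquad D_0W_2=D_+W_1+Fw,
\end{equation}
where
$$
F=\tfrac k2(\psi\bar p-\bar\psi\chi),\qquad
G=\tfrac k2\left((|\chi|^2-|\psi|^2)w+(\psi^2-\chi p)\bar w\right).
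$$
If $X$ is a combination of the $e_a$ with bounded constant coefficients, then commuting $X$ through (\ref{wm}) gives
\begin{equation}\label{comm}
|L\,du(X)|\leq C\lambda(|Ddu|+|du|).
\end{equation}
By (\ref{frame}) and (\ref{basic}), $\|Aw\|_2\leq C\|W\|_2$ and $\|A^*\chi\|_2\leq C(\|\Psi\|_2+\lambda)$. Integration by parts gives, for compactly supported $g$,
\begin{equation}\label{weitz}
\|D_xg\|_2\leq C\left(\|Ag\|_2+\|\,|du|\,g\|_2\right),
\end{equation}
and the same with $A^*$ in place of $A$.

We need one elliptic and one spectral lemma. Write $[g]_y$ for the $L^8$ norm of $g$ on the unit disk centred at $y$.

\begin{lemma}\label{elllem}
Suppose that, at some time, $M$ lies in a given compact subset of $\msi$, $\|\Psi\|_2\leq1$, $\lambda\leq 1$ and $\eps$ is small enough. Then $\|du\|_2+\|Ddu\|_2\leq C$, and hence $\int[du]_y^2\,dy\leq C$. For all compactly supported sections $g$ and all $R\geq4$,
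\begin{align}
[g]_y&\leq C\jb y^{-0.9}\|g\|_{L^2(B_1)}+CR^{0.01}\left(\|Ag\|_2+R^{-1/2}\|g\|_4\right),\label{e1}\\
[g]_y&\leq C\jb y^{0.1}\|A^*g\|_2,\label{e2}\\
[g]_y&\leq CR^{0.01}\left(\|A^*g\|_2+R^{-1/2}\|g\|_4\right).\label{e3}
\end{align}
Here $C$ depends only on $h$, $c$ and the compact set.
\end{lemma}

\begin{lemma}\label{ragelem}
Let $M\in\msi$ and $P=2M'$. On pairs of $L^2$ sections of $M^*TS^2$ consider the skew-adjoint operator $H(V_1,V_2)=(D_-V_2,D_+V_1)$, formed with the standard flat frame. For each $g\in L^2$,
$$
\sup\left\{\frac1T\int_0^T|\jb{e^{tH}V,g}|^2dt:\ \|V\|_2\leq1,\ \int V_1\bar P=0\right\}\to0\quad\mbox{as }T\to\infty.
$$
\end{lemma}

A \emph{slow sequence} is a sequence of solutions with $\eps\to0$ whose data satisfy the inequalities in (\ref{Udef}) on $\lambda$, $\psi$ and $\Psi$, for some fixed $K$, and for which the initial parameters $Q$ and $\varphi$ converge. We suppress the index of the sequence, and denote the limits again by $Q,\varphi$. Put
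$$m(w)=b^{-1}\int W_1\bar p .$$
A \emph{slow variation} is a sequence of smooth sections $w$ along these solutions, compactly supported in space, with $|Lw|\leq Cb^5(|Ddu|+|du|)$ and, at $t=0$,
\begin{equation}\label{slowvar}
\|w\|_{L^2(B_1)}\leq C_*,\quad b\|w\|_4\leq1,\quad\|W\|_2\leq K'b,\quad|m(w)|\leq1,
\end{equation}
for some fixed $K'$. We use the slow time $s=bt$.

\begin{prop}\label{adprop}
Take a slow sequence, and $S>0$ such that $\mu(s)=1-se^{i\varphi}$ does not vanish on $[0,S]$. Put $Q_s(x)=Q(x/\mu(s))$. There is a constant $C_0$, depending on $h,c,S$ and a lower bound for $|\mu|$, but \emph{not} on $K$ or $K'$, such that the following hold uniformly in $s\in[0,S]$.
\begin{enumerate}
\item[(a)] The solutions eventually exist on $[0,S/b]$. We have $M\to Q_s$ in $C^1([0,S])$, and $\psi/b\to\cd_sQ_s$ in $\Hs$. Further,
\begin{gather*}
\|\Psi\|_2\leq(K+C_0+o(1))b^2,\qquad \|D\psi\|_2+\|D\chi\|_2\leq C_0b,\qquad m(\psi/b)\to0 .
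\end{gather*}
\item[(b)] A slow variation has a subsequence converging in $\Hs$ to
$$Y_s=-\left(\tilde\xi(s)+\tilde\mu\,x/\mu(s)\right)Q_s',$$
where $\tilde\mu$ is constant, $\tilde\xi$ is affine, and both are bounded by $C_0$. The quantities $m(w)$ and $b\|w\|_4$ change by $o(1)$, and
$$\|W\|_2\leq(K'+C_0+o(1))b,\qquad \|Dw\|_2\leq C_0 .$$
\end{enumerate}
\end{prop}

\pf We run the same argument twice. The first time, $w=\psi/b$ and $K'=K$; the bound on $Lw$ is then (\ref{comm}), and $\|w\|_4\leq C/b$ by Lemma \ref{elllem}. The second time, $w$ is a slow variation and (a) is available. Constants implied by $\lesssim$ may depend on $K,K'$. Those denoted $C_0$ may not. All estimates are for sufficiently late members of the sequence.

Fix a compact neighbourhood in $\msi$ of the maps $Q(x/\nu)$, with $Q\in\K$ and $\min|\mu|\leq|\nu|\leq S+1$. Let $[0,\tau]\subset[0,S/b]$ be the largest interval on which $M$ stays in it and $\|W\|_2\leq(K'+C_0+1)b$. Here $C_0$ is the constant produced below, which does not depend on this assumed bound. By Lemma \ref{elllem} the solution continues beyond $\tau$. It suffices to prove the assertions on $[0,\tau]$, for they then imply $\tau=S/b$. It also suffices to prove them along a subsequence of any given subsequence, so assume $b\tau\to s_*$. (If $s_*=0$, Step 4 and the time integrations are vacuous.) Note that $c=1+O(b^9)$ on $B_{1/b}$.

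\medskip\noindent{\it Step 1: spatial bounds.}
By (\ref{weitz}), $\|Dw\|_2\lesssim1+\|w\|_4$. We have $e_0|w|^4\leq4|w|^3|W_1|$ and, by the Gagliardo--Nirenberg inequality, $\|w\|_6^3\lesssim\|w\|_4^2\|Dw\|_2$. The same bound holds for $-e_0|w|^4$, so $\|w\|_4$ changes by $O(1)$ on $[0,\tau]$. Integrating $D_tw$ in time gives $\|w\|_{L^2(B_1)}\lesssim1$. Now apply (\ref{e1})--(\ref{e3}) with $R=b^{-4}$. With $\varrho=\min(\jb y,1/b)$, we get
\begin{equation}\label{decay}
[w]_y\lesssim\varrho^{-0.9},\qquad[\psi]_y\lesssim b\varrho^{-0.9},\qquad[\chi]_y\lesssim b^2\varrho^{0.1}.
\end{equation}
Then (\ref{weitz}), with and without a cutoff, gives for $1\leq r\leq1/b$
\begin{equation}\label{grad}
\|Dw\|_2\lesssim1,\quad \|Dw\|_{L^2(|x|>r)}\lesssim r^{-0.9},\quad\|D\psi\|_2+\|D\chi\|_2\lesssim b.
\end{equation}
In (\ref{grad}) and the first two bounds of (\ref{decay}), the constants $K,K'$ enter only with a spare positive power of $b$, or through the $L^2(B_1)$ norms of $w$ and $\psi/b$. Once those norms are bounded by $C_0$, these estimates hold with constant $C_0$.

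\medskip\noindent{\it Step 2: the slow limit.}
The functions $u$ and $w$ are bounded in $H^2_{\rm loc}$ and $H^1_{\rm loc}$ respectively, and their $s$-derivatives are bounded in $L^1_{\rm loc}$. Along a subsequence they converge uniformly in $s$, locally in space and also in $\Hs$. The limit of $u$ is a curve $M_s$ in $\msi$, by Lemma \ref{projlem}. Moreover $p\to P:=2M_s'$ in $L^2(\C)$ and $\psi/b\to\cd_sM_s$, so that $M\to M_s$ in $C^1$.

The limit $Y_s$ of $w$ is holomorphic, since $Aw\to0$, and it decays by (\ref{decay}). As $|M_s'|$ is comparable to $\jb x^{-2}$, it follows that $Y_s$ is an affine function times $M_s'$. Applied to $\psi/b$, this shows that $M_s(\infty)$ is constant. So $M_s=Q((x-\xi(s))/\nu(s))$, and the normalization gives
$$\xi(0)=\xi'(0)=0,\qquad \nu(0)=1,\qquad \nu'(0)=-e^{i\varphi}.$$
In the target coordinate in which $Q=1/x$,
$$
M_s=\frac{\nu}{x-\xi},\qquad Y_s=\frac{\tilde\mu}{x-\xi}+\frac{\nu\tilde\xi}{(x-\xi)^2},
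$$
with $\tilde\mu,\tilde\xi$ Lipschitz in $s$. Thus $D_sY=\tilde\mu'/x+O(|x|^{-2})$ at infinity. But $D_sY$ is the weak-$*$ limit of $W_1/b$ in $L^\infty_sL^2_x$, and $1/x$ is not square integrable at infinity. Hence $\tilde\mu'=0$. For $w=\psi/b$ we have $\tilde\mu=\nu'$, so $\nu=\mu$.

\medskip\noindent{\it Step 3: momentum.}
Conservation of momentum reads
$$e_0(\psi\bar p+\bar\psi\chi)=e_-(\chi\bar p)+e_+|\psi|^2+O(\lambda|du|^2).$$
Its linearization is
\begin{multline*}
e_0\left(W_1\bar p+\psi\ol{D_-w}+\ol{W_1}\chi+\bar\psi W_2\right)\\
=e_-\left(W_2\bar p+\chi\ol{D_-w}\right)+2e_+\re(W_1\bar\psi)+O\left(|du|(|Lw|+\lambda|Dw|)\right).
\end{multline*}
Integrate this against $\zeta(bx)$, using (\ref{frame}). By (\ref{decay}), $\psi$ and $\chi$ are $O(b^{0.9})$ in $L^2(B_{1/b})$. On $|x|>1/(2b)$, $p$ is $o(1)$ and $Dw$ is $O(b^{0.9})$ in $L^2$. So the flux is $o(b^2)$. The terms $ve_0$ and $\bar ve_0$ in $e_\pm$ add $o(b)$ to the integrated density, as do $\ol{W_1}\chi$ and $\bar\psi W_2$.

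The term $\psi\ol{D_-w}$ also contributes $o(b)$. Its integral over $r<|x|<1/b$ is $O(br^{-0.8})$, by summing over dyadic annuli. Its integral over $B_r$, divided by $b$, tends to $\int_{B_r}\cd_sM_s\ol{D_-Y}$. Since $\cd_sM_s$ is holomorphic, this is a boundary integral of size $O(1/r)$. We conclude that $m(w)$ changes by $o(1)$ on $[0,\tau]$.

Along a subsequence, then, $m(w)$ tends uniformly to a constant $m=\int D_sY\bar P$. Direct calculation gives
$$\int\cd_sM_s\bar P=-2\A(\xi'+c_Q\nu'),\qquad c_Q=\A^{-1}\int x|Q'|^2 .$$
Varying this, and using $\int\cd_sM_s\ol{D_-Y}=0$ and $\tilde\mu'=0$, gives $m=-2\A\tilde\xi'$.

For $w=\psi/b$ we claim $m=0$. At any sequence of times, pass to a subsequence along which $\chi/b^2$ converges locally, to $\Xi$ say. By (\ref{basic}), $D_0\psi/b^2$ converges weakly to $D_-\Xi$. By (\ref{decay}),
\begin{equation}\label{Xi}
(\cd_{x_1}-i\cd_{x_2})(\Xi\bar P)=(D_-\Xi)\bar P,\qquad[\Xi\bar P]_y\lesssim\jb y^{-1.9}.
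\end{equation}
Integration gives $\int(D_-\Xi)\bar P=0$, as claimed. Thus $\xi''=0$, so $\xi\equiv0$ and $M_s=Q_s$.

In both cases $\tilde\mu,\tilde\xi,\tilde\xi'$ are now bounded by $C_0$. Hence
\begin{equation}\label{Ybd}
|Y|\leq C_0\jb x^{-1},\qquad|D_sY|\leq C_0\jb x^{-2},
\end{equation}
and the last remark of Step 1 applies. Only the bound on $\|W\|_2$ remains.

\medskip\noindent{\it Step 4: radiation leaves the core.}
We claim that, along a subsequence and for almost every $s<s_*$,
\begin{equation}\label{weak}
W(s/b)/b\rightharpoonup(D_sY,0)\quad\mbox{weakly in }L^2 .
\end{equation}
Fix $s$ and $T$. By (\ref{lin}) and (\ref{decay}), any weak limit $\mathbf W$ of $W(s/b+t)/b$ on $0\leq t\leq T$ solves
$$
\cd_t\mathbf W=H\mathbf W+\left(0,\tfrac k2\cd_sQ_s\bar P\,Y\right),
$$
where $H$ is the operator of Lemma \ref{ragelem} for $Q_s$. Differentiating $D_+Y=0$ in $s$ shows that $(D_sY,0)$ is a stationary solution. The difference is therefore $e^{tH}V$ with $\|V\|_2\lesssim1$. By Step 3, $\int V_1\bar P=m-m=0$.

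For a test function $g$, let $J(s)=|\jb{W(s/b)/b-(D_sY,0),g}|$. This is uniformly bounded, and by (\ref{lin}) it is equicontinuous in the variable $t=s/b$. Lemma \ref{ragelem} gives, for each $s$,
$$
\lim_{T\to\infty}\ \limsup\ \frac1T\int_0^TJ(s+bt)\,dt=0,
$$
the upper limit being along the sequence. For fixed $T$, the $s$-integral of this average differs from $\int J\,ds$ by $o(1)$. Two applications of Fatou's lemma give $\int J\,ds\to0$. A diagonal argument over a countable dense set of $g$ proves (\ref{weak}). Call $s$ \emph{good} if (\ref{weak}) holds both for $w$ and for $\psi/b$.

\medskip\noindent{\it Step 5: the energy estimate.}
Say that a quantity is \emph{controlled} if it is $\lesssim b^2$ at all times and at most $(C_0+o(1))b^2$ at each good $s$. By Fatou's lemma, its integral over $[0,\tau]$ is then at most $(C_0+o(1))b$.

First, $\|G\|_2$ is controlled. By (\ref{decay}), $\||\psi|^2w\|_2\leq C_0b^2$. Also $|du||\chi||w|$ has $L^2$ norm $\lesssim b^2$, and $\lesssim b^2r^{-0.8}$ on $|x|>r$ for fixed $r$. At a good $s$, a local limit $\Xi$ of $\chi/b^2$ has $D_-\Xi=D_s\cd_sQ_s$. By (\ref{Xi}), $\Xi\bar P$ is then the Cauchy transform of a function bounded by $C_0\jb x^{-4}$. So $|\Xi||P||Y|\leq C_0\jb x^{-2}$, which gives the required bound.

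The source $Fw$ has size $b$ and must be removed. On $B=B_{1/b}$ define
$$
AA^*f=-Fw,\qquad f\in H^1_0(B),\qquad Z=A^*f .
$$
This problem is coercive by (\ref{weitz}) and (\ref{e2}), and $f$ is smooth in $t$. Let $g\in H_0^1(B)$ with $\|A^*g\|_2\leq1$, so that $[g]_y\leq C_0\jb y^{0.1}$. H\"older's inequality on unit disks gives
\begin{equation}\label{test}
|\jb{Fw,g}|\leq C_0b,\qquad\|\,|du||w||g|\,\|_2+b^{-1}\|\,|du||\psi||g|\,\|_2\leq C_0 .
\end{equation}
The two norms gain a factor $r^{-0.8}$ when restricted to $|x|>r$. The first inequality gives $\|Z\|_2\leq C_0b$.

On $B$, the commutators of $D_t$ with $A$ and $A^*$ are multiplications by functions of size $O(|du||\psi|+b^9|du|^2)$. Differentiate $AZ=-Fw$ and $Z=A^*f$ in time, and pair the first equation with $D_tf\in H_0^1(B)$. Using (\ref{test}) we obtain
$$
\|D_tZ\|_{L^2(B)}\leq C_0b^2+\sup_g|\jb{D_t(Fw),g}| ,
$$
with $g$ as above. Here $D_t=\gamma^{-1}D_0+O(b^9)D$, and by (\ref{basic})
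\begin{multline*}
D_0(Fw)=FW_1+\tfrac k2\left(D_0\psi\,\bar p-\ol{D_0\psi}\,\chi\right)w\\
+O\left((|\psi||D\psi|+|\psi|^2|du|+\lambda|du|^2)|w|\right).
\end{multline*}
The error terms contribute at most $C_0b^2$, by (\ref{decay}) and (\ref{grad}). The two explicit terms contribute $b^2$ times the pairings of $W/b$ and $\Psi/b^2$ with functions of the kind estimated in (\ref{test}). Those functions are products of factors bounded in $H^1_{\rm loc}$, and have uniformly small tails. So they are precompact in $L^2$, along the sequence and over all $g$. At a good $s$ we may therefore replace $W/b$ and $\Psi/b^2$ by their weak limits, which obey (\ref{Ybd}). Thus $\|D_tZ\|_{L^2(B)}$ is controlled.

Put $\hat Z=\zeta(bx)Z$. Then $\|D_x\hat Z\|_2\lesssim b$, by (\ref{weitz}) and Ladyzhenskaya's inequality, so $\|D_0\hat Z\|_2$ is controlled too. The pair $V=(W_1-\hat Z,W_2)$ satisfies
$$D_0V_1=D_-V_2+R_1,\qquad D_0V_2=D_+V_1+R_2,$$
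where
$$
|R|\leq C_0\left(|G|+|D_0\hat Z|+b|Z|1_B+|(1-c\,\zeta(bx))Fw|+|Lw|+\lambda|Dw|\right).
$$
The last three terms are $O(b^{2.8})$ in $L^2$. So $\|R\|_2$ is controlled. Finally,
$$e_0|V|^2=2\re e_+(V_1\ol{V_2})+2\re(V_1\ol{R_1}+V_2\ol{R_2}).$$
By (\ref{frame}), the energy $\int(|V|^2-2\re(vV_1\ol{V_2}))=(1+o(1))\|V\|_2^2$ has time derivative at most $C_0(\|V\|_2\|R\|_2+\lambda\|V\|_2^2)$. Integrating, and using $\|\hat Z\|_2\leq C_0b$ at both ends, gives $\|W\|_2\leq(K'+C_0+o(1))b$. $\Box$

\section{The collapse hypersurface}\label{hyper}

Let $C_0$ be the constant of Proposition \ref{adprop} for $S=2/3$, when $|\mu|\geq1/3$, and fix $K=2C_0$. In this section $o(1)$ denotes a quantity which tends to $0$ with $\eps_0$, uniformly on $\U$. To prove such a statement it suffices to check it along slow sequences.

Given data in $\U$ at time $t_0$, let $t_1$ be the first time at which the size has halved. Subscripts $0$ and $1$ denote values at these times. Define the \emph{turning angle}
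$$\vartheta=\arg\,(Q(t_0)^{-1}\circ Q(t_1))'(0).$$

\begin{lemma}\label{steplem}
For small $\eps_0$, $t_1$ and $\vartheta$ exist and depend smoothly on the data, $\dot\lambda<0$ on $[t_0,t_1]$, and $t_1-t_0$ is comparable to $\lambda_0/b_0$. Moreover
\begin{gather*}
b_1=(1+o(1))b_0,\qquad\sin\varphi_1=2\sin\varphi_0+o(1),\qquad
\vartheta=\varphi_1-\varphi_0+o(1).
\end{gather*}
All the inequalities (\ref{Udef}) hold at $t_1$, except possibly that on $\varphi$.
\end{lemma}

\pf Along the line $\mu(s)=1-se^{i\varphi_0}$, the modulus decreases through $1/2$ at some $s_1<2/3$. The speed $|\mu'|$ is constant, the impact angle is $\varphi(s)=\varphi_0-\arg\mu(s)$, and $|\mu|\sin\varphi(s)$ is constant. So Proposition \ref{adprop}(a) gives everything except the bounds on $\psi$ and $\Psi$.

It also shows that $v$ changes by $o(b)$. Hence, apart from a scale factor, the frame at $t_1$ differs from the old one by a Lorentz transformation $1+o(b)$. This changes $\psi$ by $o(b)|du|$. Up to $O(\lambda|du|)$, the components of $\Psi$ are the components $(e_0,e_0)$ and $(e_+,e_0)$ of the symmetric Hessian of $u$. So the change in $\Psi$ is bounded by
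$$o(b)(|D\psi|+|D\chi|)+o(b^2)(|Ddu|+|du|),$$
which is $o(b^2)$ in $L^2$. Rescaling to the new size halves $\|\Psi\|_2$. The new value is therefore at most $\frac12(K+C_0+o(1))b_0^2<Kb_1^2$. The new $\psi/b$ converges to $e^{i\varphi_1}xQ(t_1)'$, whose norm on $B_1$ is at most $C_*/2$. $\Box$

\medskip
Now consider a smooth curve of data, with parameter $\sigma$ and fixed value at infinity. Translations in space and time also give growing variations, so we work modulo these. Let $X=X^0\cd_t+cX^1\cd_{x_1}+cX^2\cd_{x_2}$, with constant coefficients in the original coordinates, and put
$$w=\cd_\sigma u+du(X),\qquad N(w)=-\im\beta_w .$$
Say that $w$ is \emph{admissible} at a given time if, after normalizing at that time, $N(w)$ exceeds each of
\begin{equation}\label{cone}
|\re\beta_w|,\quad\frac{\|w\|_{L^2(B_1)}}{C_*},\quad b\|w\|_4,\quad\frac{\|W\|_2}{K'b},\quad|m(w)|,\quad\frac{|X|}{b^{5}} .
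\end{equation}
Here $|X|$ is the size of the original coefficients. The constant $K'\geq2K$ is fixed in the next proof.

\begin{lemma}\label{conelem}
Suppose that the solutions lie in $\U$ at smoothly varying times $t_0(\sigma)$. Suppose that $w_0=\cd_\sigma u+du(X_0)$ is admissible at $t_0$, with $X_0^0=dt_0/d\sigma$. For small $\eps_0$ there is $X_1$, with $X_1^0=dt_1/d\sigma$, such that $w_1=\cd_\sigma u+du(X_1)$ is admissible at $t_1$. Writing $N_i$ for $N(w_i)$ at $t_i$,
$$
\frac{N_1}{N_0}=\frac{2\cos\varphi_0}{\cos\varphi_1}+o(1),\qquad
\frac{d\vartheta}{d\sigma}=N_1-N_0+o(N_0).
$$
\end{lemma}

\pf Normalize at $t_0$, and scale $\sigma$ so that $N_0=1$. Since $L\cd_\sigma u=0$, (\ref{comm}) and (\ref{cone}) show that $w_0$ is a slow variation. Seek
$$w_1=w_0+a^0\psi/b+a^1du(e_1)+a^2du(e_2),$$
so that $|X_1-X_0|\leq Cb^9|a|$. We impose $X_1^0=dt_1/d\sigma$, and $v_{w_1}=0$ at $t_1$.

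Near the lump, the spatial part of $X_i$ is a constant translation, up to an error which changes $w_i$ by $O(|X_i|)$ in $\Hs$. Thus $d\pr(w_i)$ is the $\sigma$-derivative of $M(t_i(\sigma))$, modulo a translation and $O(|X_i|)$. Since $\lambda(t_1)/\lambda(t_0)$ is constant and $\dot\lambda\neq0$, our first condition takes the form
$$\re\beta_{w_1}(t_1)=\re\beta_{w_0}(t_0)+O(|X_0|+|X_1|).$$
The two conditions form a linear system for $a\in\R^3$. By Proposition \ref{adprop} its matrix tends to an invertible one, because $\re(\mu'/\mu)\neq0$. So it has a solution with $|a|\leq C$, where $C$ is independent of $K'$.

In the limit $\beta_{w_0}(t_0)=\tilde\mu$ and $\beta_{w_1}(t_1)=(\tilde\mu-a^0e^{i\varphi_0})/\mu(s_1)$. Therefore the quantity
$$
\im\left(\ol{\mu\beta_w}\,e^{i\varphi_0}\right)=|\mu|\left(\re\beta_w\,\sin\varphi+N\cos\varphi\right)
$$
has the same value at both ends. So do $\re\beta_w$ and $|\mu|\sin\varphi$. This gives the formula for $N_1$; in particular $N_1\geq2-o(1)$. The angle $\vartheta$ is a smooth function of $M(t_0)$ and $M(t_1)$, unaffected by translating either. On pairs of the form $Q(x/\nu_0),Q(x/\nu_1)$ it equals $\arg\nu_0-\arg\nu_1$. This gives the formula for $d\vartheta/d\sigma$.

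It remains to check (\ref{cone}) at $t_1$. The change of frame alters $W$ by $o(b)$ in $L^2$, and both $\|W\|_2$ and $m$ are scale invariant.
\begin{itemize}
\item We have $|\re\beta_{w_1}|\leq1+o(1)$ and $|X_1|/b_1^5\leq1+o(1)$.
\item The rescaled $w_1$ tends to $-\beta_{w_1}xQ(t_1)'$. Its norm on $B_1$ is at most $\sqrt2N_1C_*/2$.
\item Rescaling multiplies $\|w\|_4$ by $\sqrt2$. The added terms have $b\|\cdot\|_4=o(1)$, since $\|\psi\|_4^2\lesssim\|\psi\|_2\|D\psi\|_2\lesssim b$. So $b_1\|w_1\|_4\leq\sqrt2+o(1)$.
\item For $j=1,2$, the pair $W$ associated with $du(e_j)$ is $(D_j\psi,D_j\chi)+O(\lambda|du|)$. So the new $\|W\|_2$ is at most $(K'+C)b$, with $C$ independent of $K'$. We fix $K'\geq\max(2K,2C)$.
\item We have $m(\psi/b)\to0$. Also $m(du(e_j))\to\int D_s(\cd_{x_j}Q_s)\bar P$, which vanishes by Step 3 above, since $\tilde\xi$ is constant for a translation. So $|m(w_1)|\leq1+o(1)$.
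\end{itemize}
Each entry of (\ref{cone}) is thus less than $N_1$. $\Box$

\medskip\noindent{\bf Proof of Theorem \ref{main}:}
Start from data in $\U$ at $t_0=0$ and apply Lemma \ref{steplem} repeatedly. This gives times $t_n$ with $\lambda(t_n)=2^{-n}\lambda(0)$, and turning angles $\vartheta_n$ for the intervals $[t_n,t_{n+1}]$. By that lemma,
\begin{equation}\label{angles}
\vartheta_n=\varphi_n+O(\alpha^3)+o(1),\qquad\varphi_{n+1}=2\varphi_n+O(\alpha^3)+o(1),
\end{equation}
where the terms $O(\alpha^3)$ are less than $\alpha/100$. If $|\vartheta_n|\leq\alpha$, then $|\varphi_{n+1}|<3\alpha$, the solution lies in $\U$ at $t_{n+1}$, and we continue. Otherwise we stop.

Let $\U_\pm$ consist of the data for which we stop with $\pm\vartheta_n>\alpha$, and let $\Col$ consist of those for which we never stop. If $\vartheta_n=\pm\alpha$, then $\pm\vartheta_{n+1}>\alpha$ by (\ref{angles}). Together with continuity of the $\vartheta_n$, this shows that $\U_\pm$ are open. We take $\eps_0$ so small that all ratios $b_{n+1}/b_n$ and $N_{n+1}/(2N_n)$ lie in $[2^{-\alpha/2},2^{\alpha/2}]$.

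\medskip
(i) The increments $t_{n+1}-t_n$ are comparable to $2^{-n}\lambda(0)/b_n$. They therefore sum to some $T\leq C\lambda(0)/b_0$, and $T-t_n\leq C2^{-n(1-\alpha/2)}\lambda(0)/b_0$. This gives the lower bound on $\lambda$. The upper bound and the convergence of $\xi$ follow from $|\dot\lambda|+|\dot\xi|\leq C\eps$. Since $\lambda\to0$ and $\|\nabla(u-M)\|_2\leq C\eps$, energy concentrates at a point as $t\to T$.

\medskip
(ii) If we stop at step $n$, then $0.9\alpha<\pm\varphi_n<3\alpha$. Put $t'=t_n$ and apply Proposition \ref{adprop}(a) with $S=3$. The modulus of $\mu$ falls to $|\sin\varphi_n|$ and returns to $1$ at $s=2\cos\varphi_n$. By then $\arg\mu$ has changed by $\mp(\pi-2|\varphi_n|)$. The convergence is in $C^1$, so (ii) follows, as does the bound on $t''$.

\medskip
(iii) We first show that $\Col$ is not empty. Fix $Q\in\K$, take $b$ small, and put $R=b^{-3}$. In units in which $\lambda=1$ and $c(0)=1$, take the data $(Q,be^{i\varphi}xQ')$ and cut them off by setting
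$$u=\zeta(x/R)/x,\qquad u_t=-be^{i\varphi}\zeta(x/R)/x$$
for large $|x|$, in the target coordinate in which $Q=1/x$. Scale these data down to any size less than $b^{20}$. They have $\eps^2=O(b^2\log R)$, $v=O(b^3)$ and $\|\Psi\|_2=o(b^2)$. Their speed and impact angle are $(1+o(1))b$ and $\varphi+o(1)$. For $|\varphi|\leq2\alpha$ they form a path in $\U\cap\X_\rho$, whose ends lie in $\U_-$ and $\U_+$ by (\ref{angles}). By connectedness the path meets $\Col$.

Next consider a curve in $\U$, parametrized by a compact interval $I$, for which $\cd_\sigma u$ is admissible at $t=0$ with $X=0$. Let $I_n\subset I$ be the set of $\sigma$ for which we have not stopped before step $n$. By Lemma \ref{conelem} and induction, $I_n$ is an interval, and on it
\begin{equation}\label{expand}
C^{-1}2^{n(1-\alpha/2)}\leq\frac{d\vartheta_n}{d\sigma}\leq C2^{n(1+\alpha/2)}.
\end{equation}
Since $|\vartheta_n|<4\alpha$ on $I_n$, the length of $I_n$ is at most $C2^{-n(1-\alpha/2)}$. So the curve meets $\Col$ at most once.

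Suppose it does so at $\sigma_*$. Then $|\vartheta_n(\sigma_*)|<0.6\alpha$ for all $n$, by (\ref{angles}). If $\sigma$ stops at step $n$, monotonicity of $\vartheta_n$ shows that $\sigma$ lies in $\U_\pm$ according as $\pm(\sigma-\sigma_*)>0$. Moreover $|\vartheta_n(\sigma)-\vartheta_n(\sigma_*)|$ lies between $0.4\alpha$ and $5\alpha$. As $\lambda_{\min}$ is comparable to $2^{-n}$, (\ref{expand}) gives the stated bounds on $\lambda_{\min}$.

Finally, take any point of $\Col\cap\X_\rho$. Consider the tangent vector to $\X_\rho$ with Cauchy data
$$w=i\psi/b,\qquad D_0w=iD_0\psi/b .$$
It has $W=i\Psi/b$ and $\beta_w=-ie^{i\varphi}+o(1)$. Also $m(w)=o(1)$, $b\|w\|_4=o(1)$ and $\|w\|_{L^2(B_1)}\leq C_*/2+o(1)$. So it is admissible.

Use the exponential map and parallel transport of the target to form a chart $(\sigma,z)$ centred at the given point, in which this vector is $\cd_\sigma$. Along each $\sigma$-line the value at infinity is fixed, and admissibility persists near the origin. On the line $z=0$, the points $\sigma=\pm\sigma_0$ lie in $\U_\pm$, for small $\sigma_0>0$. By openness the same holds on nearby lines. Each of these lines therefore meets $\Col$ in exactly one point $\sigma_*(z)$. Openness of $\U_\pm$ makes $\sigma_*$ continuous. $\Box$

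\medskip
The theorem explains why collapse appears stable in symmetric calculations.

\begin{cor}
Let $h$ be round and $c(\bar x)=c(x)$. Every datum in $\U$ which is invariant under $x\mapsto\bar x$ combined with a reflection of $S^2$ lies in $\Col$. In particular, for $c\equiv1$ every corotational datum in $\U$ collapses, and is a limit of smooth data whose lumps bounce as in Theorem \ref{main}(ii).
\end{cor}

\pf The symmetry is preserved by the flow, and by the construction of $\pr$ in the appendix. So $Q(t_n)^{-1}\circ Q(t_{n+1})$ commutes with complex conjugation. Since $\vartheta_n$ is small, it must vanish. Now apply Theorem \ref{main}(iii). $\Box$

\section{Lumps on closed surfaces}\label{closed}

Let $\Sigma$ be any closed Riemannian surface. Let $N$ be $S^2$ or $\RP$ with any metric, and let $\A$ be the area of its universal cover.

\begin{thm}\label{closedthm}
Let $(f,f_1)$ be smooth data for maps $\Sigma\to N$, with energy $E$, and let $x_0\in\Sigma$ and $\delta>0$. In the homotopy class obtained by attaching a sphere to $f$ at $x_0$, with either orientation, there is an open set of smooth data, of energy less than $E+\A+\delta$, which is divided in two by a nonempty hypersurface. Data on the hypersurface blow up in finite time by collapse of a lump near $x_0$. For the other data the lump bounces, as in Theorem \ref{main}(ii).
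\end{thm}

\pf Choose an isothermal coordinate at $x_0$ with the desired orientation, and extend its conformal factor to a function $c$ on $\C$. Changing the energy by less than $\delta/2$, we may assume that $(f,f_1)=(q,0)$ on a small disk $B_{3r}$. Lift $q$ to $S^2$ if necessary. The construction in (iii) above gives a datum in $\Col\cap\X_{r/2}$, with value $q$ at infinity, and with $\eps$ and $\lambda/b$ as small as we wish. Insert it in $B_{r/2}$.

Given data on $\Sigma$ close to the result, cut them off in a chart about $q$ in two ways. Cutting off between radii $2r$ and $3r$, and keeping the inside, gives planar data in $\U$. Cutting off between radii $r/2$ and $r$, and keeping the outside, gives data on $\Sigma$ close to $(f,f_1)$. The lifespan of the latter is bounded below independently of the inserted lump. By finite propagation speed the two solutions agree near $|x|=3r/2$ for a fixed time, and so patch together to give the solution on $\Sigma$. For small $\lambda/b$ this time exceeds $T$ and $t''$.

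Partition the data on $\Sigma$ according to their planar parts. The transverse vector used in (iii) is supported in $|x|\leq r/2$, so the last paragraph of that proof applies unchanged. $\Box$

\begin{cor}
For round metrics, such hypersurfaces of collapsing data occur with energy arbitrarily close to the minimum in each of the following classes: maps $S^2\to S^2$ of any degree $n\neq0$, and maps $\RP\to\RP$ of any odd absolute degree $n\geq3$.
\end{cor}

\pf In the first case we may assume $n>0$. Take $f_1=0$ and $f$ rational of degree $n-1$. In the second case take $f$ harmonic of absolute degree $n-2$, so that $E=(n-2)\A/2$. Attaching a suitably oriented sphere adds two antipodal lumps to the lift of $f$. This gives absolute degree $n$, for which the minimum energy is $n\A/2=E+\A$. $\Box$

\medskip
These are the classes whose moduli spaces are shown to be geodesically incomplete in \cite{sadspe,spe}.

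\section{Concluding remarks}\label{conc}

Theorem \ref{main} concerns the first approach to collapse of a single small lump. It follows a bouncing lump until it has grown by an arbitrarily large prescribed factor, but does not exclude a later collapse. Whether generic solutions of nearly minimal energy are smooth for all time is not decided here.

The geodesic approximation enters only through the leading order law $\mu''=0$. That law comes from the logarithmic divergence of the $L^2$ norm of the scaling mode, which is why it does not depend on the metrics. The corrections to it determine the exact rate of collapse, which we have not computed. In the corotational case the rate is known to be a constant multiple of $(T-t)e^{-\sqrt{|\log(T-t)|}}$ to leading order \cite{rr,kim}, and it is natural to expect the same on all of $\Col$. One also expects $\Col$ to be differentiable, whereas only continuity has been shown.

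\section*{Appendix: Proofs of Lemmas \ref{projlem}, \ref{elllem} and \ref{ragelem}}

\subsection*{Lemma \ref{projlem}}

We use the rigidity estimate of \cite{bms,top}: for a degree one map $u$ into the round sphere, there is $M\in\msi$ with
$$\|\nabla(u-M)\|_2\leq C\|u_{x_1}+iu_{x_2}\|_2 .$$
The right side is $O(\eps)$, since $h$ is conformal to the round metric. By the Poincar\'e inequality, $u\circ M^{-1}$ is within $O(\eps)$ in $H^1(S^2)$ of the identity plus a constant vector. This vector is $O(\eps)$, because $|u|=1$.

Now impose the six conditions
$$\int_{S^2}(u\circ M^{-1}-{\rm id})\cdot Y=0\quad\mbox{for all conformal vector fields }Y,$$
using the round metric. After changing variables to $\C$, they are affine in $u\in\Hs$ and smooth in $M$. At $u=M$ their derivative in $M$ is a nonsingular Gram matrix. The implicit function theorem gives a locally unique solution $\pr(u)$, smooth in $u$, with the stated bounds. Any two M\"obius maps close to $u$ in $\dot H^1$ are close to each other in $\msi$. So $\pr$ is well defined, and it inherits the invariance of the conditions.

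\subsection*{Lemma \ref{elllem}}

By (\ref{frame}) and (\ref{basic}), the $L^2$ norms of $A\psi$ and $A^*\chi$ are bounded, and $\|Ap\|_2\leq C(1+\|D\psi\|_2)$. So (\ref{weitz}) gives $\|Ddu\|_2^2\leq C(1+\|du\|_4^4)$. Since $\nabla M$ is bounded, $(|du|-C)_+$ is $O(\eps)$ in $L^2$ for suitable $C$. Ladyzhenskaya's inequality for this function gives
$$\|du\|_4^4\leq C(1+\eps^2\|Ddu\|_2^2),$$
and the last term can be absorbed. This proves the first assertion.

For the rest, use the linear complex coordinate, close to the given one, in which $A=2D_{\bar x}$. Write the curvature as $[D_{x_1},D_{x_2}]=-i\Omega$. Then $\int\Omega=4\pi$ by Gauss--Bonnet, and $\|\Omega\|_2\leq C$. Also $\int_{|x|>r}|\Omega|$ is as small as we wish, if $r$ is large and $\eps$ is small. There is a holomorphic frame $\mathsf s$ with
$$\log|\mathsf s(x)|=-\frac1{2\pi}\int\log|x-y|\,\Omega(y)\,dy .$$
The part of the integral over $B_r$ equals a constant close to $-2$ times $\log\jb x$, plus a bounded function. For the remaining part use
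$$\left|\log\frac{|x-y|}{|x'-y|}\right|\leq\log(1+|x-x'|)+\log^-|x-y|+\log^-|x'-y| .$$
With $\delta=0.01$, we obtain for all $x,x'$
$$\frac{\jb x^2|\mathsf s(x)|}{\jb{x'}^2|\mathsf s(x')|}\leq C\jb{x-x'}^\delta .$$

Let $\Gamma(x)=\jb x^\delta/|x|$. If $g$ has compact support and vanishes on $B_{1/2}$, the Cauchy formula for $g/(x^2\mathsf s)$ gives $|g|\leq C\,\Gamma*|Ag|$. For general $g$, apply this to $(1-\zeta)\,\zeta((\cdot-y)/R)\,g$. Convolution with the part of $\Gamma$ on a bounded set maps $L^2$ to $L^8$, and the $L^2$ norm of $\Gamma$ on $1<|x|<2R$ is $O(R^\delta)$. So the term containing $Ag$ contributes $CR^\delta\|Ag\|_2$ to the local $L^8$ norm. The derivatives of the two cutoffs contribute $C\jb y^{\delta-1}\|g\|_{L^2(B_1)}$ and $CR^{\delta-1/2}\|g\|_4$. The remaining piece $\zeta g$ is estimated by the Cauchy formula for $\zeta g/\mathsf s$. This proves (\ref{e1}).

For $A^*$, regard $\bar g$ as a section of the dual bundle, with holomorphic frame $\mathsf s^{-1}$. In the Cauchy formula at $x$, insert the factor $((1+\bar xx')/\jb x^2)^j$. It is holomorphic in $x'$, equals $1$ at $x'=x$, and has modulus at most $(\jb{x'}/\jb x)^j$. Hence, for $j=1,2$,
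$$|g(x)|\leq C\int\left(\frac{\jb x}{\jb{x'}}\right)^{2-j}\Gamma(x-x')\,|A^*g(x')|\,dx' .$$
For $j=1$, the square of the $L^2$ norm of the kernel over $|x-x'|>1$ is at most $C\jb x^{2\delta}\log(2+|x|)$. This gives (\ref{e2}). Taking $j=2$ and inserting the cutoff $\zeta((\cdot-y)/R)$ gives (\ref{e3}).

\subsection*{Lemma \ref{ragelem}}

Suppose $HV=i\tau V$ with $\tau\neq0$. Then $V_1$ is an eigenfunction, with eigenvalue $\tau^2>0$, of
$$-D_-D_+=-D_{x_1}^2-D_{x_2}^2-\Omega .$$
This is a magnetic Schr\"odinger operator with smooth coefficients, whose field and potential are $O(|x|^{-4})$. Such operators have no positive eigenvalues \cite{iu}, so $V=0$.

If $HV=0$, then $V_1/P$ is entire and $V_1\in L^2$, so $V_1$ is a constant multiple of $P$. Also $V_2\bar P$ is antiholomorphic and integrable, so $V_2=0$. Thus $H$ has continuous spectrum on the orthogonal complement of $(P,0)$, and we may assume that $g$ lies in this complement.

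The quantity to be estimated is the norm of the operator $T^{-1}\int_0^Te^{-tH}(g\otimes g^*)e^{tH}dt$. The square of its Hilbert--Schmidt norm is
$$T^{-2}\int_0^T\!\!\int_0^T|\jb{e^{(t-t')H}g,g}|^2\,dt\,dt',$$
which tends to $0$ by Wiener's theorem, as in the proof of the RAGE theorem \cite{rs}.

\end{document}
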